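\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\Tr}{\mathsf T}
\newcommand{\DD}{\mathbf D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Degenerate kicks and Navier--Stokes on the sphere]{Exponential Mixing of the Navier--Stokes Equations on the Sphere under Degenerate Discrete-Time Kicks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier--Stokes equations on the two-dimensional sphere, perturbed at equally spaced times by independent bounded kicks. We prove uniqueness of the invariant measure and exponential mixing, for every viscosity and every period, when the law of the kicks is bounded below by the Lebesgue measure near the origin along the fifteen spherical harmonics of degrees one to three. All finite-dimensional projections converge in total variation. Earlier results require either a number of forced modes that grows as the viscosity decreases, or infinitely many random parameters per unit of time. The proof uses a discrete Malliavin calculus, under a H\"ormander condition checked at a single point, together with a uniform exponential dichotomy for the tangent flow. This dichotomy also shows that the attractor of the deterministic equations is a Lipschitz graph over finitely many modes.
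\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}

A random force acting on a few large scales of a fluid is expected to select a unique statistical equilibrium, because the nonlinearity passes the randomness on to the other scales. For the Navier--Stokes equations on the two-dimensional torus with a force that is white in time, this is a theorem of Hairer and Mattingly \cite{HM06,HM08}. We prove a discrete-time counterpart of their theorem on the sphere.

Let $\mathbb S^2\subset\RR^3$ be the unit sphere and let $H$ be the space of real square-integrable functions on $\mathbb S^2$ with mean zero. In terms of the vorticity $w$, the equations with viscosity $\nu>0$ read
\begin{equation}\label{eq:NS}
\partial_t w+u[w]\cdot\nabla w=\nu\Delta w,\qquad u[w](x)=x\times\nabla\Delta^{-1}w(x).
\end{equation}
Let $(S_t)_{t\ge0}$ be the associated semigroup on $H$. Given a period $\tau>0$ and i.i.d.\ random variables $\eta_n\in H$, the kicked fluid is the Markov chain
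\begin{equation}\label{eq:chain}
w_{n+1}=S_\tau(w_n)+\eta_{n+1},\qquad n\ge0 .
\end{equation}

The ergodic theory of such chains goes back to Kuksin and Shirikyan \cite{KS00}; see also \cite{MY02} and the monograph \cite{KS12}. In these works the kicks must act on all the determining modes, whose number tends to infinity as $\nu\to0$. Mixing with a set of forced modes that does not depend on $\nu$ is known for white noise \cite{HM06,HM08} and for bounded noises such as random Haar series \cite{KNS20}. Unique ergodicity is known for jump noises with infinitely many small jumps \cite{PZZ24}. Noises localized in space are treated in \cite{Sh15,LXZ26}. All these noises contain infinitely many random parameters in a bounded time interval. For a degenerate force with finitely many parameters per period, Agrachev, Kuksin, Sarychev and Shirikyan \cite{AKSS07} showed on the torus that finite-dimensional projections have densities, for periods outside a discrete set. To our knowledge, uniqueness of the invariant measure for \eqref{eq:chain}, with a fixed finite set of forced modes and arbitrary viscosity, was open on every surface.

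Our main result settles this question on the sphere, for bounded kicks. Assume for instance that $\eta_n$ is uniformly distributed in a centered ball, of any radius, of the space of spherical harmonics of degrees $1$, $2$ and $3$. Then, for all $\nu,\tau>0$, the chain has a unique invariant probability measure $\mu$, and
\begin{equation}\label{eq:intro}
|\EE[f(w_n)\mid w_0=w]-\mu(f)|\le C(1+\|w\|)e^{-\gamma n}\,(\|f\|_\infty+\operatorname{Lip}f).
\end{equation}
If $f$ depends on finitely many coordinates, the Lipschitz constant can be dropped, with constants depending on those coordinates. See Theorem \ref{th:main}.

The probabilistic scheme is the one developed by Rey \cite{Rey24} for finite-dimensional chains approximating a hypoelliptic diffusion, after \cite{BR16}. A Lebesgue lower bound on the innovations gives a Nummelin splitting \cite{Nu78}, and one differentiates with respect to the regular component only. Non-degeneracy is proved for the discrete dynamics itself, from brackets computed at one point. A localized integration by parts then turns a rate for smooth test functions into a rate in total variation. In our setting the time step is not small and the state space is infinite-dimensional, so two new ingredients are needed.

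The first one replaces the expansion in the time step by an expansion in the amplitude of the kicks, around the fluid at rest. It shows that, on a block of kicks of positive probability, the Malliavin derivative approximately reaches any prescribed finite set of modes. There are no exceptional periods (Theorem \ref{th:hormander}).

Such blocks are rare, and perturbations may grow exponentially between them. A single block must therefore cancel the growth over an arbitrarily long future, at a bounded cost. The second ingredient makes this possible: the linearized equation has an exponential dichotomy in every high spectral gap of the Laplacian, uniformly over bounded trajectories (Theorem \ref{th:dich}). At degree $l$, the gap and the transport term are both of order $l$, so the usual cone argument \cite{MPS88} does not apply to large velocities. We remove the off-diagonal part of the transport by a bounded change of variables. The idea comes from Weinstein's averaging method \cite{We77} and its use for damped waves \cite{Sj00}. Related changes of variables appear in the theory of inertial manifolds in one space dimension \cite{Vu11,KZ17}. Our version is elementary and requires no regularity in time, which allows for the kicks.

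The dichotomy relies on the spectrum of the sphere and on a uniform bound for the trajectories. The torus and unbounded kicks are not covered by this paper.

\subsection{Organization of the paper}
Section \ref{sec:main} states the regularization property (Theorem \ref{th:reg}), the mixing theorem (Theorem \ref{th:main}) and a consequence for the deterministic attractor (Corollary \ref{cor:attr}). Section \ref{sec:mall} sets up the calculus and deduces these results from Theorems \ref{th:dich} and \ref{th:hormander}, which are proved in Section \ref{sec:est}. Two technical lemmas are proved in the Appendix.

\subsection{Notations}
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $H$. For $l\ge1$, $E_l$ is the eigenspace of $-\Delta$ with eigenvalue $\lambda_l=l(l+1)$, and $\pi_l$ is the orthogonal projection onto it. We put $\pi_l=0$ for $l\le0$ and
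\[
E_{\le N}=E_1\oplus\dots\oplus E_N,\qquad \Pi_N=\pi_1+\dots+\pi_N,\qquad \Pi_N^\perp=I-\Pi_N,\qquad E=E_{\le3}.
\]
Thus $\dim E=15$. The Euclidean norm of $E^k$ is $|\cdot|$. The Sobolev space $H^s$ has norm $\|f\|_s^2=\sum_l\lambda_l^s\|\pi_lf\|^2$. The Poisson bracket and the transport operator are
\[
\{f,g\}(x)=x\cdot(\nabla f\times\nabla g),\qquad \Tr[v]g=-u[v]\cdot\nabla g=-\{\Delta^{-1}v,g\}.
\]
Since $u[v]$ is divergence free, $\Tr[v]$ is skew-symmetric. Unnumbered constants $c,C>0$ may change from line to line.

\section{Main results}\label{sec:main}

\subsection{A class of Markov semigroups}

\noindent\textbf{Definition of the semigroups.}
Fix $\nu,\tau>0$ and write $S=S_\tau$, $q=e^{-2\nu\tau}$ and $\cP_nf(w)=\EE_w[f(w_n)]$, where $\EE_w$ refers to \eqref{eq:chain} started at $w$. We use the following classical properties of \eqref{eq:NS}, which come from the usual energy estimates; see \cite{Il90,CRT99} and \cite[Chapter 2]{KS12}.
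\begin{enumerate}[label=(S\arabic*)]
\item $\|S_tw\|\le e^{-2\nu t}\|w\|$ for $w\in H$ and $t\ge0$.
\item $S:H\to H$ is of class $\mathcal C^2$, and its first two derivatives are bounded on bounded sets. Its derivative is the propagator on $[0,\tau]$ of the linearized equation
\begin{equation}\label{eq:lin}
\partial_t\xi=\nu\Delta\xi+\Tr[w(t)]\xi+\Tr[\xi]w(t).
\end{equation}
\item $S$ maps bounded subsets of $H$ to bounded subsets of $H^2$, and $\sup_{t\le\tau}\|S_tw\|_2$ is bounded on bounded subsets of $H^2$.
\end{enumerate}

\noindent\textbf{Hypotheses on the kicks.} The $\eta_n$ are i.i.d.\ and satisfy the following two assumptions.
\begin{enumerate}[label=$\mathbf A_{\arabic*}$.]
\item There is $b>0$ such that $\|\eta_1\|_2\le b$ almost surely.
\item There are $\varepsilon_*,r_*>0$ and a probability measure $\vartheta$ on $H$, whose support contains $0$, such that for every Borel set $\Gamma\subset H$,
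\[
\PP(\eta_1\in\Gamma)\ge\varepsilon_*\int_H\int_{\{z\in E,\ \|z\|<r_*\}}\mathbf 1_\Gamma(z+y)\dd z\,\vartheta(\mathrm dy).
\]
\end{enumerate}
No relation between $\nu,\tau,b,\varepsilon_*$ and $r_*$ is required. The main case is $\vartheta=\delta_0$.

Let $b'=b+2r_*+1$, let $B$ be the closed centered ball of $H$ with radius $b'/(1-q)$, and set
\[
\cX=\Big\{x\in B:\ \|x\|_2\le b+\sup_{y\in B}\|Sy\|_2\Big\}.
\]
The set $\cX$ is convex and compact in $H$, and it is invariant for the chain. By (S1), $\|w_n\|\le q^n\|w_0\|+b/(1-q)$. Hence
\begin{equation}\label{eq:absorb}
w_n\in\cX\quad\text{almost surely, as soon as }n\ge C\log(2+\|w_0\|).
\end{equation}

\subsection{A regularization property}
For a finite-dimensional subspace $F\subset H$, let $\Pi_F$ be the orthogonal projection onto $F$.

\begin{theorem}\label{th:reg}
Assume $\mathbf A_1$ and $\mathbf A_2$, and let $F\subset H$ be finite-dimensional. There are $c,C>0$ such that, for every $x\in\cX$ and $k\ge1$, one can construct together with the chain a random variable $\Theta\in[0,1]$ with the following properties.
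\begin{enumerate}[label=\textbf{\Alph*.}]
\item For all $f\in\mathcal C^1_b(F)$ and $h\in F$,
$\ |\EE_x[\Theta\,\partial_hf(\Pi_Fw_k)]|\le e^{Ck}\|h\|\,\|f\|_\infty$.
\item $\PP_x(\Theta<1)\le Ce^{-ck}$.
\end{enumerate}
\end{theorem}

\subsection{Exponential mixing}

\begin{theorem}\label{th:main}
Let $\nu,\tau>0$ and assume $\mathbf A_1$ and $\mathbf A_2$. Then the chain \eqref{eq:chain} has a unique invariant probability measure $\mu$ on $H$, and the following properties hold.
\begin{enumerate}[label=\textbf{\Alph*.}]
\item There are $C,\gamma>0$ such that \eqref{eq:intro} holds for all $w\in H$, $n\ge0$ and bounded Lipschitz $f:H\to\RR$.
\item For every finite-dimensional $F\subset H$, the measure $\mu\circ\Pi_F^{-1}$ has a density on $F$. Moreover, there are $C_F,\gamma_F>0$ such that, for all $w\in H$, $n\ge0$ and bounded measurable $f:F\to\RR$,
\[
|\EE_w[f(\Pi_Fw_n)]-\mu(f\circ\Pi_F)|\le C_F(1+\|w\|)e^{-\gamma_Fn}\|f\|_\infty .
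\]
\end{enumerate}
\end{theorem}

\begin{remark}
The projection in part \textbf{B} cannot be removed. If the kicks take values in $E$, the law of $w_n$ is carried by a $\mathcal C^1$ image of $E^n$. Its projection is singular when $\dim F>15n$, so the law of $w_n$ is singular with respect to $\mu$ for every $n$.
\end{remark}

\begin{example}
Let $(e_j)$ be an orthonormal basis of spherical harmonics, ordered by degree. Let $\eta_n=\sum_jb_j\xi_{jn}e_j$, where the $\xi_{jn}\in[-1,1]$ are i.i.d.\ with a density bounded below near $0$, and $\sum_jb_j^2\|e_j\|_2^2<\infty$. This is the type of force used in \cite{KS00}. Assumptions $\mathbf A_1$ and $\mathbf A_2$ hold as soon as $b_1,\dots,b_{15}\neq0$, with $\vartheta$ the law of $\Pi_3^\perp\eta_1$. All the other $b_j$ may vanish.
\end{example}

The dichotomy used in the proof has the following deterministic consequence. For a smooth $g\in H$, the equation $\partial_tw=\nu\Delta w+\Tr[w]w+g$ has a global attractor $\mathcal A$. It is bounded in $H^2$ and is a union of trajectories defined for all $t\in\RR$ \cite{Il90,CRT99}.

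\begin{corollary}\label{cor:attr}
For every $\nu>0$ and every smooth $g\in H$, there are $M$ and $N$ such that
\[
\|w-w'\|\le M\|\Pi_N(w-w')\|,\qquad w,w'\in\mathcal A .
\]
The bi-Lipschitz map $\Pi_N|_{\mathcal A}$ sends the trajectories on $\mathcal A$ to solutions of an ordinary differential equation on $E_{\le N}$ with a Lipschitz vector field.
\end{corollary}

A reduction to a finite system on the sphere was proposed in \cite{TW93} by means of the Kwak transform. That approach meets a difficulty caused by Jordan blocks, which is analysed in \cite{KZ22}. We do not use it.

\section{A discrete Malliavin approach to mixing}\label{sec:mall}

\subsection{The splitting and the differential calculus}
Let $O$ be the closed centered ball of radius $r_*$ in $E$. Fix a smooth probability density $\rho$ on $E$ that is positive in the interior of $O$ and vanishes elsewhere, and let $m_*=\min(1/2,\varepsilon_*/\|\rho\|_\infty)$. By $\mathbf A_2$ we may realize the kicks as
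\begin{equation}\label{eq:split}
\eta_n=\chi_nU_n+Y_n,\qquad Y_n=\chi_nV_n+(1-\chi_n)V_n' .
\end{equation}
Here all the variables $\chi_n,U_n,V_n,V_n'$ are independent, $\chi_n$ is Bernoulli with parameter $m_*$, $U_n$ has density $\rho$, $V_n$ has law $\vartheta$, and $V'_n$ carries the rest of the law. By $\mathbf A_1$, $\|Y_n\|\le b+r_*$ almost surely.

Let $\Phi_k(x,\eta_1,\dots,\eta_k)$ be the state reached from $x$ after $k$ kicks. Kicks of norm at most $b'$ leave $B$ invariant. By (S2) and the chain rule, there is $C_1>0$ such that
\begin{equation}\label{eq:C1}
\|D\Phi_k\|+\|D^2\Phi_k\|\le e^{C_1k}\qquad\text{on }B\times\{\max_i\|\eta_i\|\le b'\},\quad k\ge1,
\end{equation}
where the derivatives are taken in all the variables.

The tangent flow $J_{i,k}=DS(w_{k-1})\cdots DS(w_i)$, with $J_{k,k}=I$, is the propagator of \eqref{eq:lin} on $[i\tau,k\tau]$ along the kicked trajectory. The Malliavin derivative of $w_k$ is its derivative with respect to $U=(U_1,\dots,U_k)$:
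\[
\DD w_k:E^k\to H,\qquad \DD w_k\,v=\sum_{i=1}^k\chi_iJ_{i,k}v_i .
\]
The next lemma gives the integration by parts and its analogue for finite shifts. We always apply it conditionally on $(\chi_n,Y_n)_{n\ge1}$. It is proved in the Appendix.

\begin{lemma}\label{lem:ibp}
There is $C>0$ such that, for every $k\ge1$ and $v\in\mathcal C^1(O^k;E^k)$,
\begin{align}
|\EE[Dg(U)v(U)]|&\le e^{Ck}\|v\|_{\mathcal C^1}\|g\|_\infty&&\text{for bounded }g\in\mathcal C^1(E^k),\label{eq:ibp}\\
|\EE[g(U+v(U))]-\EE[g(U)]|&\le e^{Ck}\|v\|_{\mathcal C^1}&&\text{for measurable }g:E^k\to[0,1].\label{eq:shift}
\end{align}
\end{lemma}

\subsection{The tangent flow}
Set $\omega_N=\nu(N+1)^2$, the midpoint of $\nu\lambda_N$ and $\nu\lambda_{N+1}$. The following estimate says that a solution of the linear equation is controlled by its high modes at the initial time and its low modes at the final time.

\begin{theorem}\label{th:dich}
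For all $\nu,R>0$ there are $M\ge1$ and $N_0\ge3$ with the following property. Let $t_*\ge0$, let $w:[0,t_*]\to H^2$ be measurable with $\|w(t)\|_2\le R$, and let $K(t)$ be strongly measurable operators on $H$ with $\|K(t)\|\le R$. If $\xi\in L^2(0,t_*;H^1)\cap H^1(0,t_*;H^{-1})$ solves
\begin{equation}\label{eq:lingen}
\partial_t\xi=\nu\Delta\xi+\Tr[w(t)]\xi+K(t)\xi ,
\end{equation}
then, for every $N\ge N_0$,
\begin{equation}\label{eq:dich}
\|\xi(0)\|+e^{\omega_Nt_*}\|\xi(t_*)\|\le M\big(\|\Pi_N^\perp\xi(0)\|+e^{\omega_Nt_*}\|\Pi_N\xi(t_*)\|\big).
\end{equation}
\end{theorem}

Note that $M$ depends neither on $t_*$ nor on $N$. The Sobolev embedding gives
\begin{equation}\label{eq:K}
\|\Tr[\xi]w\|\le\|u[\xi]\|_{L^4}\|\nabla w\|_{L^4}\le C\|\xi\|\,\|w\|_2 .
\end{equation}
By (S3), the theorem therefore applies to \eqref{eq:lin}, with one value of $R$, along almost every kicked trajectory started in $\cX$. From now on, $M$ and $N_0$ correspond to this value.

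\subsection{The Malliavin derivative}
The next result is a H\"ormander property of the discrete dynamics at the point $0$. We write $D_z\Phi_n$ for the derivative with respect to the kicks, restricted to $E^n$.

\begin{theorem}\label{th:hormander}
Let $\nu,\tau>0$, $N\ge3$ and $\varepsilon>0$. There are $n\ge1$, kicks $z\in E^n$ with $\max_i\|z_i\|<\varepsilon$, and a linear map $L:E_{\le N}\to E^n$ such that
\begin{equation}\label{eq:horm}
\|D_z\Phi_n(0,z)L\zeta-\zeta\|\le\varepsilon\|\zeta\|,\qquad\zeta\in E_{\le N}.
\end{equation}
\end{theorem}

Together, the two theorems show that one favorable block of kicks gives control at all later times.

\begin{proposition}\label{prop:block}
Let $N\ge N_0$. There are $n_0\ge1$, $p\in(0,1)$, $C_2>0$ and independent events $\cG_1,\cG_2,\dots$ of probability $p$ with the following property. Let $w_0\in\cX$, $j\ge1$, $i=jn_0$, $k\ge i$ and $t=(k-i)\tau$. Then, almost surely on $\cG_j$:
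\begin{enumerate}[label=\textbf{\Alph*.}]
\item for every $y\in E_{\le N}$, there is $v\in E^k$ such that
\[
\Pi_N\DD w_k\,v=y,\qquad\|\DD w_k\,v\|\le M\|y\|,\qquad|v|\le C_2e^{\omega_Nt}\|y\|;
\]
\item for every $\xi\in H$, there is $v\in E^k$ such that
\[
\|J_{i,k}\xi+\DD w_k\,v\|\le2Me^{-\omega_Nt}\|\xi\|,\qquad|v|\le C_2\|\xi\| .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Apply Theorem \ref{th:hormander} with $\varepsilon=\min(r_*,1/(8M))$. Since $D\Phi_n$ is continuous, \eqref{eq:horm} holds with the constant $1/(4M)$ at every point of a neighborhood of $(0,z)$ in $H\times H^n$. By (S1), a fixed number $n'$ of sufficiently small kicks brings all of $\cX$ as close to $0$ as we wish.

Put $n_0=n'+n$. Let $\cG_1$ be the event on which $\chi_1=\dots=\chi_{n_0}=1$, the variables $V_1,\dots,V_{n_0}$ and $U_1,\dots,U_{n'}$ are small, and $(U_{n'+1},\dots,U_{n_0})$ is close to $z$. The tolerances are chosen so that $(w_{n'},\eta_{n'+1},\dots,\eta_{n_0})$ lies in the above neighborhood for every $w_0\in\cX$. This event has probability $p\in(0,1)$, because $0\in\operatorname{supp}\vartheta$ and $\rho>0$ inside $O$. Let $\cG_j$ be the same event with all indices shifted by $(j-1)n_0$.

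On $\cG_j$, let $L_j\zeta\in E^k$ be the vector with $L\zeta$ in positions $i-n+1,\dots,i$ and zeros elsewhere. Since $\cX$ is invariant, we have
\[
\DD w_k\,L_j=J_{i,k}G,\qquad\text{where }G:E_{\le N}\to H,\quad\|G\zeta-\zeta\|\le\frac{\|\zeta\|}{4M}.
\]

\textbf{Step 2.} Apply \eqref{eq:dich} on $[i\tau,k\tau]$ with the initial value $\xi+G\zeta$. We have $\|\xi+G\zeta\|\ge\frac34\|\zeta\|-\|\xi\|$ and $M\|\Pi_N^\perp(\xi+G\zeta)\|\le M\|\xi\|+\frac14\|\zeta\|$. Therefore
\begin{equation}\label{eq:key}
\tfrac12\|\zeta\|+e^{\omega_Nt}\|J_{i,k}(\xi+G\zeta)\|\le2M\|\xi\|+Me^{\omega_Nt}\|\Pi_NJ_{i,k}(\xi+G\zeta)\| .
\end{equation}
Taking $\xi=0$ shows that $\Pi_NJ_{i,k}G$ is injective on $E_{\le N}$, hence bijective. For \textbf{A}, take $\xi=0$ and solve $\Pi_NJ_{i,k}G\zeta=y$. For \textbf{B}, solve $\Pi_NJ_{i,k}(\xi+G\zeta)=0$. In both cases \eqref{eq:key} gives the result with $v=L_j\zeta$ and $C_2=4M\|L\|$.
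\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{th:reg}]
Choose $N\ge N_0$ such that $\|\Pi_N^\perp\varphi\|\le\|\varphi\|/(4M)$ for all $\varphi\in F$. Let
\[
\sigma=(\Pi_F\DD w_k)(\Pi_F\DD w_k)^*:F\to F
\]
be the Malliavin covariance matrix of $\Pi_Fw_k$. Suppose that $\cG_j$ occurs for some $j\le k/n_0$. For a unit vector $\varphi\in F$, Proposition \ref{prop:block} \textbf{A} with $y=\Pi_N\varphi$ gives $v$ such that $|v|\le C_2e^{\omega_N\tau k}$ and
\[
\langle\DD w_k\,v,\varphi\rangle\ge\|\Pi_N\varphi\|^2-M\|\Pi_N^\perp\varphi\|\ge\tfrac12 .
\]
Thus $\langle\sigma\varphi,\varphi\rangle\ge(2|v|)^{-2}$. It follows that $\det\sigma\ge e^{-C_3k}$, with $C_3$ independent of $k$ and $x$.

Let $\Psi:\RR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Set $\Theta=\Psi(e^{C_3k}\det\sigma)$. Then $\PP_x(\Theta<1)\le(1-p)^{\lfloor k/n_0\rfloor}$, which proves \textbf{B}.

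Now let $v=\Theta\,(\Pi_F\DD w_k)^*\sigma^{-1}h$, extended by $0$ where $\Theta=0$. By \eqref{eq:C1} and Cramer's rule, $v$ is a $\mathcal C^1$ function of $U\in O^k$ with $\|v\|_{\mathcal C^1}\le e^{Ck}\|h\|$. The derivative of $f(\Pi_Fw_k)$ in the direction $v$ is $\Theta\,\partial_hf(\Pi_Fw_k)$. Hence \textbf{A} follows from \eqref{eq:ibp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The regularized control in Step 1 is that of \cite{HM06}. Steps 2 and 3 adapt coupling arguments from \cite{HM08,Sh15,KNS20}.

\textbf{Step 1. Contraction of a small moment.} Take $N\ge N_0$ with $\omega_N\tau\ge1$. Choose $j_0$ such that $(1-p)^{j_0}e^{C_1}\le\frac1{10}$, and let $\cG=\cG_1\cup\dots\cup\cG_{j_0}$. Let $x\in\cX$, $h\in H$ and $k\ge j_0n_0$, and start the chain at $x$. On $\cG_j$ with $j\le j_0$, apply Proposition \ref{prop:block} \textbf{B} to $\xi=J_{0,jn_0}h$. We find, on $\cG$, a vector $v$ with\[
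\|J_{0,k}h+\DD w_k\,v\|\le C_4e^{-k}\|h\|,\qquad|v|\le C_4\|h\|,
\]
where $C_4$ does not depend on $k$. To obtain a control that is smooth in $U$, we use
\[
v_h=-\big((\DD w_k)^*\DD w_k+e^{-2k}I\big)^{-1}(\DD w_k)^*J_{0,k}h ,
\]
which minimizes $\|J_{0,k}h+\DD w_k\,v\|^2+e^{-2k}|v|^2$. Comparing with the above $v$ on $\cG$, and with $0$ elsewhere, we obtain
\[
\|J_{0,k}h+\DD w_k\,v_h\|\le r\|h\|,\qquad r=2C_4e^{-k}\mathbf 1_{\cG}+e^{C_1k}\mathbf 1_{\cG^c}.
\]
We have $\EE[r^{1/k}]\le(2C_4)^{1/k}e^{-1}+\frac1{10}$. We fix $k$ so large that $\EE[r^{1/k}]\le\frac12$. In Steps 2 and 3, constants may depend on this $k$.

\textbf{Step 2. Nearby points.} By \eqref{eq:C1}, $\|v_h\|_{\mathcal C^1(O^k)}\le C\|h\|$. Write $W(x,U)$ for $w_k$ as a function of $x$ and $U$, with the other variables of \eqref{eq:split} frozen. Let $x'=x+h\in\cX$, with $h$ so small that $|v_h|\le1$. Taylor's formula and \eqref{eq:C1} give
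\begin{equation}\label{eq:taylor}
\|W(x',U+v_h)-W(x,U)\|\le r\|h\|+C\|h\|^2 .
\end{equation}

For $\varepsilon>0$, consider on $H$ the distance $\mathsf d(y,y')=1\wedge(\|y-y'\|/\varepsilon)^{1/k}$. Let $[f]$ be the Lipschitz constant of $f:\cX\to\RR$ for $\mathsf d$. Suppose that $[f]\le1$. Extend $f$ to $H$ with the same Lipschitz constant, and add a constant so that $0\le f\le1$. If $\|h\|\le\varepsilon$, then $\|h\|\le\varepsilon\,\mathsf d(x,x')$. For small $\varepsilon$, \eqref{eq:shift} and \eqref{eq:taylor} then yield
\begin{align*}
|\cP_kf(x')-\cP_kf(x)|&\le\big|\EE[f(W(x',U))-f(W(x',U+v_h))]\big|+\EE\big[\mathsf d\big(W(x',U+v_h),W(x,U)\big)\big]\\
&\le\big(C\varepsilon+\EE[r^{1/k}]+(C\varepsilon)^{1/k}\big)\,\mathsf d(x,x').
\end{align*}
We fix $\varepsilon$ so that the last factor in parentheses is at most $\frac34$. If $\|h\|>\varepsilon$, the left-hand side is at most $1=\mathsf d(x,x')$. In particular $[\cP_kf]\le[f]$.

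\textbf{Step 3. Distant points, and proof of A.} The origin belongs to the support of the law of $\eta_1$. By (S1), there are $m\ge1$ and an event of probability $p'>0$ on which $\|w_{mk}\|\le\varepsilon/4$ for every $w_0\in\cX$. If $[f]\le1$ and $\|x-x'\|>\varepsilon$, we deduce that
\[
|\cP_{mk}f(x)-\cP_{mk}f(x')|\le\big(1-p'(1-2^{-1/k})\big)\,\mathsf d(x,x').
\]
For nearby points, we apply Step 2 to $\cP_{(m-1)k}f$. Hence $[\cP_{mk}f]\le\theta[f]$ for some $\theta<1$. Since $[f]\le2\|f\|_\infty+\varepsilon\operatorname{Lip}f$, the oscillation of $\cP_nf$ on $\cX$ is at most $Ce^{-\gamma n}(\|f\|_\infty+\operatorname{Lip}f)$.

The chain is Feller on the compact set $\cX$, so it has an invariant probability measure $\mu$ there. This gives \eqref{eq:intro} for $w\in\cX$. By \eqref{eq:absorb} and the Markov property, it holds for all $w\in H$ after decreasing $\gamma$. Uniqueness of $\mu$ on $H$ follows.

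\textbf{Step 4. Proof of B.} In this step $k\ge1$ and $\varepsilon\in(0,1]$ are free parameters again. Let $f\in\mathcal C^1_b(F)$ with $\|f\|_\infty\le1$. Set $f_\varepsilon(y)=\EE[f(y+\varepsilon Z)]$, where $Z$ is a standard Gaussian vector of $F$, independent of everything else. Write
\[
f(y+\varepsilon Z)-f(y)=\varepsilon\int_0^1\partial_Zf(y+s\varepsilon Z)\dd s .
\]
Applying Theorem \ref{th:reg} to the translates of $f$, conditionally on $Z$, we get
\begin{equation}\label{eq:smooth}
|\EE_x[(f-f_\varepsilon)(\Pi_Fw_k)]|\le C(\varepsilon e^{Ck}+e^{-ck}),\qquad x\in\cX .
\end{equation}
By the Markov property, the same bound holds with $w_n$ in place of $w_k$ for every $n\ge k$. It also holds under $\mu$.

Functions of $\mathcal C^1_b(F)$ determine the total variation distance. Letting $\varepsilon\to0$ and then $k\to\infty$, we see that $\mu\circ\Pi_F^{-1}$ is the limit in total variation of its Gaussian convolutions. It therefore has a density.

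Finally $\operatorname{Lip}f_\varepsilon\le C/\varepsilon$. For $x\in\cX$ and $n\ge k$, part \textbf{A} and \eqref{eq:smooth} give
\[
|\EE_x[f(\Pi_Fw_n)]-\mu(f\circ\Pi_F)|\le C(\varepsilon e^{Ck}+e^{-ck}+\varepsilon^{-1}e^{-\gamma n}).
\]
We may assume $C\ge\gamma$. Take $\varepsilon=e^{-\gamma n/2}$ and $k=\lceil\gamma n/(4C)\rceil$, and use \eqref{eq:absorb} as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:attr}]
The difference $\xi$ of two complete trajectories $w,w'$ in $\mathcal A$ solves \eqref{eq:lingen} with $K(t)\xi=\Tr[\xi]w'(t)$. By \eqref{eq:K}, Theorem \ref{th:dich} applies on $[-t,0]$, with $R$ determined by $\mathcal A$. It gives
\[
\|\xi(0)\|\le Me^{-\omega_Nt}\|\xi(-t)\|+M\|\Pi_N\xi(0)\| .
\]
Letting $t\to\infty$ proves the first claim. By skew-symmetry, $\|\Pi_N\Tr[v]v'\|\le C_N\|v\|\,\|v'\|$. Hence $\Pi_N(\nu\Delta w+\Tr[w]w+g)$ is a Lipschitz function of $\Pi_Nw$ for $w\in\mathcal A$. It extends to a Lipschitz vector field on $E_{\le N}$.
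\end{proof}

\section{Estimates on the tangent flow and on the Malliavin derivative}\label{sec:est}

\subsection{Preliminaries}
For an operator $X$ defined on spherical harmonics and $m\in\mathbb Z$, the $m$-th diagonal of $X$ is
\[
X_m=\sum_{l\ge1}\pi_{l+m}X\pi_l .
\]
It maps the spaces $E_l$ into mutually orthogonal spaces, so its norm on $H$ is $\sup_l\|X_m\pi_l\|$. We also set
\begin{equation}\label{eq:g}
g_m(l)=\lambda_{l+m}-\lambda_l=m(2l+m+1),\qquad\text{so that}\quad|g_m(l)|\ge|m|\lambda_l^{1/2}\quad\text{if }l,\,l+m\ge1.
\end{equation}

We record four elementary facts about $\Tr[v]$. First, $\|\Tr[v]f\|\le\|u[v]\|_\infty\|f\|_1$. Skew-symmetry and interpolation then give
\begin{equation}\label{eq:half}
\|\Tr[v]f\|_{-1/2}\le\|u[v]\|_\infty\|f\|_{1/2}.
\end{equation}

Second, the bracket $\{f,f'\}$ can be computed with the gradients of $\RR^3$. The bracket of two polynomials of degrees $d$ and $l$ is therefore a polynomial of degree at most $d+l-1$. With skew-symmetry, this gives
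\begin{equation}\label{eq:band}
\Tr[v]_m=0\qquad\text{if }v\in E_{\le d}\text{ and }|m|\ge d .
\end{equation}

Third, if $v\in E_l$, the three components of $u[v]$ are rotation derivatives of $\Delta^{-1}v$, so they belong to $E_l$. The addition theorem gives $\|f\|_\infty\le Cl^{1/2}\|f\|$ on $E_l$, whence $\|u[v]\|_\infty\le Cl^{-1/2}\|v\|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:tail}
\|u[\Pi_d^\perp v]\|_\infty\le Cd^{-2}\|v\|_2,\qquad v\in H^2,\ d\ge1 .
\end{equation}

Fourth, \eqref{eq:band} shows that $\Tr[v]_m=\Tr[\Pi_{|m|}^\perp v]_m$. Thus \eqref{eq:tail} implies
\begin{equation}\label{eq:diag}
\|\Tr[v]_m\pi_l\|\le C|m|^{-2}\lambda_l^{1/2}\|v\|_2,\qquad m\ne0 .
\end{equation}
The constants in \eqref{eq:tail} and \eqref{eq:diag} are universal.

A product of two diagonals has size at most of order $l^2$ on $E_l$. Their commutator is smaller by a factor $l$, as the next lemma shows. It is proved in the Appendix.

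\begin{lemma}\label{lem:comm}
For every $d\ge1$ there is $C_d$ such that, for all $v,v'\in E_{\le d}$, $m,m'\in\mathbb Z$ and $l\ge1$,
\[
\big\|\,[\Tr[v]_m,\Tr[v']_{m'}]\,\pi_l\big\|\le C_d\,l\,\|v\|\,\|v'\| .
\]
\end{lemma}

\subsection{Proof of Theorem \ref{th:dich}}
Let $d\ge2$ be an integer, to be chosen in Step 4. We split the transport term into
\[
X(t)=\Tr[\Pi_dw(t)]=\sum_{|m|<d}X_m(t),\qquad X^\perp(t)=\Tr[\Pi_d^\perp w(t)] .
\]
The plan is to remove $X-X_0$ by a change of variables $e^{A(t)}$ whose norm is bounded independently of $d$.

\textbf{Step 1. Construction of $A$.} For $0<|m|<d$ and $l,l+m\ge1$, define
\begin{equation}\label{eq:A}
A_m(t)\pi_l=
\begin{cases}
\displaystyle-\int_0^te^{-\nu|g_m(l)||t-s|}X_m(s)\pi_l\dd s&\text{if }m>0,\\[3mm]
\displaystyle\phantom{-}\int_t^{t_*}e^{-\nu|g_m(l)||t-s|}X_m(s)\pi_l\dd s&\text{if }m<0.
\end{cases}
\end{equation}
Put $A_m\pi_l=0$ if $l+m\le0$, and $A=\sum_{0<|m|<d}A_m$. In both cases of \eqref{eq:A}, we have $\partial_tA_m\pi_l=-X_m\pi_l-\nu g_m(l)A_m\pi_l$. Since $[\Delta,A_m]\pi_l=-g_m(l)A_m\pi_l$, this means that
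\begin{equation}\label{eq:homol}
\partial_tA-\nu[\Delta,A]=-(X-X_0).
\end{equation}

By \eqref{eq:g} and \eqref{eq:diag}, $\|A_m\pi_l\|\le CR\nu^{-1}|m|^{-3}$. Moreover $(\lambda_{l+m}/\lambda_l)^{\pm1/2}\le1+|m|$. For $|s|\le1$, the norm of $A_m$ on $H^s$ is therefore at most $CR\nu^{-1}|m|^{-2}$, which is summable in $m$. Hence there is $\kappa=e^{CR/\nu}$, independent of $d$ and $t_*$, such that
\begin{equation}\label{eq:kappa}
\|e^{\theta A(t)}\|_{H^s\to H^s}\le\kappa,\qquad|\theta|\le1,\quad|s|\le1 .
\end{equation}

\textbf{Step 2. Commutators.} We claim that $[A(t),X_{m'}(t)]$ is bounded on $H$ by a constant $C(d,\nu,R)$, for every $|m'|<d$. It suffices to bound $[A_m(t),X_{m'}(t)]\pi_l$ uniformly in $l$. For $l\le2d$, this follows from Step 1.

For $l>2d$, write $a=\nu|g_m(l)|$ and $a'=\nu|g_m(l+m')|$. Up to its sign, $[A_m(t),X_{m'}(t)]\pi_l$ is the integral, over $s\in[0,t]$ or $s\in[t,t_*]$, of
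\[
e^{-a|t-s|}\,[X_m(s),X_{m'}(t)]\pi_l+\big(e^{-a'|t-s|}-e^{-a|t-s|}\big)X_m(s)X_{m'}(t)\pi_l .
\]
By Lemma \ref{lem:comm}, the first term contributes $O(l/a)=O(1)$. The second one contributes $O(l^2|1/a-1/a'|)$. This is also $O(1)$, because $|a-a'|\le2\nu d^2$ and $a,a'\ge\nu l/2$. The claim follows.

\textbf{Step 3. The conjugated equation.} Let $\zeta(t)=e^{A(t)}\xi(t)$. The operator $A(t)$ is bounded and strongly continuous on $H^s$ for $|s|\le1$. It has finitely many diagonals, so by \eqref{eq:homol} its time derivative is bounded from $H^1$ to $H$. Hence $\zeta$, like $\xi$, belongs to $L^2(0,t_*;H^1)\cap H^1(0,t_*;H^{-1})$. Duhamel's formula for the exponential and \eqref{eq:homol} give
\[
\partial_t(e^A)-\nu[\Delta,e^A]=-\int_0^1e^{\theta A}(X-X_0)e^{(1-\theta)A}\dd\theta .
\]
It follows that
\begin{equation}\label{eq:conj}
\partial_t\zeta=\nu\Delta\zeta+X_0\zeta+\widetilde K\zeta+e^AX^\perp e^{-A}\zeta ,
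\end{equation}
where
\[
\widetilde K=e^AKe^{-A}+(e^AXe^{-A}-X)-\int_0^1\big(e^{\theta A}(X-X_0)e^{-\theta A}-(X-X_0)\big)\dd\theta .
\]
For $Z=X$ and $Z=X-X_0$, we have $e^{\theta A}Ze^{-\theta A}-Z=\int_0^\theta e^{sA}[A,Z]e^{-sA}\dd s$. By Step 2 and \eqref{eq:kappa}, $\widetilde K(t)$ is bounded on $H$ by a constant $\widetilde C=\widetilde C(d,\nu,R)$.

\textbf{Step 4. A monotone quadratic form.} By \eqref{eq:half}, \eqref{eq:tail} and \eqref{eq:kappa}, the norm of $e^AX^\perp e^{-A}$ from $H^{1/2}$ to $H^{-1/2}$ is at most $C\kappa^2Rd^{-2}$. Since $\kappa$ does not depend on $d$, we can fix $d$ so that this is at most $\nu/4$. We then fix $N_0\ge3$ such that $\widetilde C\le\nu N_0/2$.

For $N\ge N_0$, let $\Sigma=\Pi_N^\perp-\Pi_N$ and $\mathcal Q(t)=\langle\Sigma\zeta(t),\zeta(t)\rangle$. The operator $X_0$ is skew-symmetric and commutes with $\Sigma$, so $\langle X_0\zeta,\Sigma\zeta\rangle=0$. Pairing \eqref{eq:conj} with $\Sigma\zeta$ and using $\lambda_l^{1/2}\le2l$, we obtain
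\[
\tfrac12\mathcal Q'+\omega_N\mathcal Q\le\nu\sum_{l\ge1}\Big(-|\lambda_l-(N+1)^2|+\frac N2+\frac l2\Big)\|\pi_l\zeta\|^2 .
\]
We have $|\lambda_l-(N+1)^2|\ge N+1$ for $l\le N$, and $|\lambda_l-(N+1)^2|\ge l$ for $l>N$. Every term of the sum is therefore nonpositive, and
\begin{equation}\label{eq:mono}
e^{2\omega_Nt_*}\mathcal Q(t_*)\le\mathcal Q(0).
\end{equation}

\textbf{Step 5. The end points.} By \eqref{eq:A}, $A(0)$ lowers the degree and $A(t_*)$ raises it. Thus $\Pi_N^\perp e^{A(0)}\Pi_N=0$ and $\Pi_Ne^{A(t_*)}\Pi_N^\perp=0$. With \eqref{eq:kappa}, this gives
\begin{align*}
\mathcal Q(0)&=2\|\Pi_N^\perp\zeta(0)\|^2-\|\zeta(0)\|^2\le2\kappa^2\|\Pi_N^\perp\xi(0)\|^2-\kappa^{-2}\|\xi(0)\|^2,\\
\mathcal Q(t_*)&=\|\zeta(t_*)\|^2-2\|\Pi_N\zeta(t_*)\|^2\ge\kappa^{-2}\|\xi(t_*)\|^2-2\kappa^2\|\Pi_N\xi(t_*)\|^2 .
\end{align*}
Inserting these bounds in \eqref{eq:mono} proves \eqref{eq:dich} with $M=2\kappa^2$. \qed

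\subsection{Proof of Theorem \ref{th:hormander}}
Call a finite-dimensional subspace $V\subset H$ \emph{accessible} if the conclusion of the theorem holds, for every $\varepsilon>0$, with $V$ in place of $E_{\le N}$. The space $E=E_{\le3}$ is accessible, with $n=1$ and $z=0$. By induction, it suffices to prove the following statement: if $l\ge3$ and $V$ is accessible with $E_{\le l}\subset V\subsetneq E_{\le l+1}$, then $V\oplus\RR y$ is accessible for some $y\in E_{l+1}\setminus V$.

\textbf{Step 1. The brackets.} Let $h\in E_2$ and $a>0$. Since $\Delta^{-1}h=-h/6$, we have $\Tr[h]h=0$ and $S_t(ah)=ae^{-6\nu t}h$. Along this exact solution, \eqref{eq:lin} becomes
\begin{equation}\label{eq:linh}
\partial_t\xi=\nu\Delta\xi+ae^{-6\nu t}B_h\xi,\qquad B_h\xi=\big\{h,(\tfrac16+\Delta^{-1})\xi\big\} .
\end{equation}
The vector $B_h\xi$ is the double Lie bracket of the drift with the constant fields $h$ and $\xi$. We have $B_hE_j\subset E_{\le j+1}$. Let $B_h^+=\sum_j\pi_{j+1}B_h\pi_j$ be the part of $B_h$ that raises the degree. We claim that
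\begin{equation}\label{eq:span}
\operatorname{span}\big\{(B_h^+)^{l-2}e:\ h\in E_2,\ e\in E_3\big\}=E_{l+1}.
\end{equation}
Saturation properties of this type appear in \cite{AS08} for controls acting in continuous time.

The left-hand side of \eqref{eq:span} is invariant under rotations, and $E_{l+1}$ is irreducible. It is therefore enough to find one nonzero vector. Take $h=x_3^2-\frac13$, so that $\{h,\cdot\}=-2x_3\partial_\phi$, where $\phi$ is the longitude. The associated Legendre functions satisfy $(2j+1)x_3P_j^1=jP_{j+1}^1+(j+1)P_{j-1}^1$. Hence
\[
B_h^+\big(P_j^1(x_3)\cos(\phi-\phi_0)\big)=\frac{2j}{2j+1}\Big(\frac16-\frac1{\lambda_j}\Big)P_{j+1}^1(x_3)\sin(\phi-\phi_0).
\]
The coefficient is nonzero for $j\ge3$, which proves \eqref{eq:span}. We now fix $h\in E_2$ and $e\in E_3$ such that $y=(B_h^+)^{l-2}e$ does not belong to $V$.

\textbf{Step 2. Expansion over one period.} Let $\zeta_a:[0,\tau]\to E_{\le l}$ solve the finite-dimensional equation
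\[
\zeta_a'=\nu\Delta\zeta_a+ae^{-6\nu t}\,\Pi_lB_h\zeta_a,\qquad\zeta_a(\tau)=e .
\]
Then $\zeta_a=\sum_{i\ge0}a^i\zeta^{(i)}$, where $\zeta^{(0)}(t)=e^{12\nu(\tau-t)}e$ and
\[
\zeta^{(i+1)}(t)=-\int_t^\tau e^{-6\nu s}\,e^{\nu(t-s)\Delta}\,\Pi_lB_h\zeta^{(i)}(s)\dd s .
\]
By induction, $\zeta^{(i)}$ takes values in $E_{\le3+i}$. For $3+i\le l$, the same induction gives
\[
\pi_{3+i}\zeta^{(i)}(t)=(-1)^i\alpha_i(t)(B_h^+)^ie,\qquad\text{with }\alpha_i>0\text{ on }[0,\tau).
\]
The sign is constant because $e^{\nu(t-s)\Delta}$ acts on each $E_j$ as a positive scalar. Therefore, uniformly on $[0,\tau]$,
\[
\Pi_l^\perp B_h\zeta_a(t)=B_h^+\pi_l\zeta_a(t)=(-a)^{l-3}\alpha_{l-3}(t)\,y+O(a^{l-2}).
\]

Let $J^a_{t,\tau}$ be the propagator of \eqref{eq:linh}, so that $J^a_{0,\tau}=DS(ah)$. As $a\to0$, it stays bounded and converges strongly to $e^{\nu(\tau-t)\Delta}$. Duhamel's formula gives
\begin{equation}\label{eq:expand}
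DS(ah)\zeta_a(0)-e=\int_0^\tau ae^{-6\nu t}J^a_{t,\tau}\,\Pi_l^\perp B_h\zeta_a(t)\dd t=a^{l-2}\big(\beta y+o(1)\big),
\end{equation}
where
\[
\beta=(-1)^{l-3}\int_0^\tau e^{-6\nu t}e^{-\nu\lambda_{l+1}(\tau-t)}\alpha_{l-3}(t)\dd t .
\]
This number is nonzero for all $\nu,\tau>0$.

\textbf{Step 3. Adding one kick.} The space $V$ is the sum of $E_{\le l}$ and a subspace of $E_{l+1}$, so it is invariant under $\Delta$. Define linear maps $\mathcal M_a:V\times E\to H$ and $\mathcal L_a:V\oplus\RR y\to V\times E$ by
\[
\mathcal M_a(v,e')=DS(ah)v+e',\qquad\mathcal L_av=(e^{-\nu\tau\Delta}v,0)\ \ (v\in V),\qquad\mathcal L_ay=\frac{(\zeta_a(0),-e)}{\beta a^{l-2}} .
\]
By \eqref{eq:expand}, $\mathcal M_a\mathcal L_a$ tends to the inclusion of $V\oplus\RR y$ into $H$ as $a\to0$. Given $\varepsilon>0$, fix $a$ such that the distance between these two maps is less than $\varepsilon/2$, and $\|ah\|<\varepsilon/2$.

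Since $V$ is accessible, for every $\varepsilon'>0$ there are $n,z,L$ satisfying the conclusion of the theorem on $V$ with accuracy $\varepsilon'$. By (S1), $\|\Phi_n(0,z)\|\le\varepsilon'/(1-q)$. Consider the sequence
\[
\tilde z=(z_1,\dots,z_{n-1},z_n+ah,0)\in E^{n+1}.
\]
The last kick enters $\Phi_n$ additively. Hence, for $(v,e')\in V\times E$,
\[
D_z\Phi_{n+1}(0,\tilde z)(Lv,e')=DS\big(\Phi_n(0,z)+ah\big)\,D_z\Phi_n(0,z)Lv+e' .
\]
As $\varepsilon'\to0$, this map of $(v,e')$ converges to $\mathcal M_a$ in operator norm, by continuity of $DS$. For $\varepsilon'$ small, the kicks $\tilde z$ and the linear map $(L\times I)\mathcal L_a$ satisfy the conclusion of the theorem on $V\oplus\RR y$ with accuracy $\varepsilon$. \qed

\appendix
\section{Proof of technical lemmas}

\subsection{Proof of Lemma \ref{lem:ibp}}
Let $\rho_k=\rho^{\otimes k}$, $D=15k$ and $\epsilon=\|v\|_{\mathcal C^1}=\sup(|v|+\|Dv\|)$. The number $\Lambda=\operatorname{vol}(O^k)\,\|\nabla\rho_k\|_\infty$ satisfies $D+\Lambda\le e^{Ck}$. Since $\rho_k$ vanishes on the boundary of $O^k$,
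\[
|\EE[Dg(U)v(U)]|=\Big|\int_{O^k}g\operatorname{div}(\rho_kv)\Big|\le(D+\Lambda)\,\epsilon\,\|g\|_\infty .
\]
This is \eqref{eq:ibp}.

For \eqref{eq:shift}, we may assume $D\epsilon\le1$. Since $O^k$ is convex, $u\mapsto u+v(u)$ is injective on $O^k$. Its Jacobian determinant is at least $(1-\epsilon)^D\ge1-D\epsilon$. For $0\le g\le1$, a change of variables gives
\[
\EE[g(U)]\ge(1-D\epsilon)\int_{O^k}g(u+v(u))\,\rho_k(u+v(u))\dd u\ge\EE[g(U+v(U))]-(D+\Lambda)\epsilon .
\]
The opposite inequality follows by applying this one to $1-g$. \qed

\subsection{Proof of Lemma \ref{lem:comm}}
By bilinearity, we may fix $v$ and $v'$ in a basis of $E_{\le d}$. By \eqref{eq:band}, we may assume $|m|,|m'|<d$. It suffices to consider large $l$. The idea is to express each diagonal through differential operators.

Let $X^{(0)}=\Tr[v]$ and $X^{(j+1)}=[-\Delta,X^{(j)}]$. Then $X^{(j)}$ is a scalar differential operator of order at most $j+1$ with smooth coefficients, so $\|X^{(j)}\pi_l\|=O(l^{j+1})$. Moreover,
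\begin{equation}\label{eq:vdm}
X^{(j)}\pi_l=\sum_{|i|<d}g_i(l)^j\,\Tr[v]_i\,\pi_l .
\end{equation}
For $l\ge d$, the numbers $g_i(l)=2il+O(1)$, $|i|<d$, are distinct. Define $f_0(l),\dots,f_{2d-2}(l)$ by
\[
\sum_jf_j(l)s^j=\prod_{|i|<d,\ i\ne m}\frac{s-g_i(l)}{g_m(l)-g_i(l)} .
\]
Each $f_j$ is a rational function of $l$ with $f_j(l)=O(l^{-j})$. Consequently,
\begin{equation}\label{eq:fdiff}
f_j(l+i)-f_j(l)=O(l^{-j-1}),\qquad|i|<d .
\end{equation}
Let $F_j=\sum_{l\ge d}f_j(l)\pi_l$. By \eqref{eq:vdm}, $\Tr[v]_m=\sum_jX^{(j)}F_j$ on $E_l$ for $l\ge d$. In the same way, $\Tr[v']_{m'}=\sum_kY^{(k)}F_k'$ on these spaces, where $Y^{(k)}$ and $F'_k$ are built from $v'$ and $m'$.

Since $F_j$ and $F_k'$ commute,
\[
[X^{(j)}F_j,Y^{(k)}F_k']=[X^{(j)},Y^{(k)}]F_jF_k'+X^{(j)}[F_j,Y^{(k)}]F_k'-Y^{(k)}[F_k',X^{(j)}]F_j .
\]
All these operators change the degree by a bounded amount. The commutator $[X^{(j)},Y^{(k)}]$ of two scalar differential operators has order at most $j+k+1$, so the first term is $O(l)$ on $E_l$. By \eqref{eq:fdiff}, $\|[F_j,Y^{(k)}]\pi_l\|=O(l^{k-j})$. The second term is thus $O(l^{j+1}\,l^{k-j}\,l^{-k})=O(l)$ on $E_l$, and the third one is treated symmetrically. Summing over $j$ and $k$ completes the proof. \qed

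\end{document}
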